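# Sampling colourings of linear hypergraphs at the local lemma threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

Fix $k\ge3$, $\Delta$ and $q\ge 7\Delta^{1/(k-1)}$. We give polynomial-time algorithms to sample and approximately count the proper $q$-colourings of linear $k$-uniform hypergraphs of maximum degree $\Delta$. This proves a conjecture of Feng, Guo and Wang. Previous algorithms needed either order $\Delta^{2/(k-1)}$ colours or a number of colours growing with the number of vertices. For even $q\ge4$ the problem is hard when $q<\Delta^{1/(k-1)}$, so the bound is optimal up to the factor 7.

We also sample and count the solutions of arbitrary linear $k$-CNF formulas of degree up to $2^{(1-o(1))k}$. The previous exponent was $k/2$, and the new one is optimal.

## 1. Introduction

A hypergraph is *linear*, or *simple*, if any two edges share at most one vertex. A colouring is *proper* if no edge is monochromatic. By the Lovász local lemma, every $k$-uniform hypergraph of maximum degree $\Delta$ has a proper colouring with $O(\Delta^{1/(k-1)})$ colours.

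For general hypergraphs, approximate counting is hard already at about $\Delta^{2/k}$ colours [GGW]. Feng, Guo and Wang [FGW] conjectured that this gap disappears for linear hypergraphs: the computational transition for sampling should occur around the local lemma threshold, with exponent roughly $1/k$.

### 1.1 Previous results

The best known sufficient conditions for sampling colourings of linear hypergraphs on $n$ vertices are as follows.

| Source | Condition |
|---|---|
| Anastos and Frieze [AF] | $q\ge\max\{C_k\log n,\ 500k^3\Delta^{1/(k-1)}\}$ |
| Feng, Guo and Wang [FGW] | $q\ge100\,\Delta^{(2+\delta)/(k-4/\delta-4)}$ and $k\ge 20(1+\delta)/\delta$ |
| Liu, Wang, Yin, Zhang and Zhou [LWYZZ] | $q\ge(4\mathrm e k^2\Delta^2)^{1/(k-1)}$ |
| **This paper** | $q\ge 2(4k\Delta)^{1/(k-1)}$ |

The third row comes from the recent counting and sampling local lemma of [LWYZZ]; see also [Ach, JMP]. That theorem covers all constraint satisfaction problems with $4\mathrm e p(d+1)^2\le1$, where $p$ is the violation probability and $d$ the dependency degree. For general instances the square is necessary.

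For $k$-CNF formulas the same theorem allows $\Delta$ of order $2^{k/2}/k$. To my knowledge, no better exponent was known for general linear formulas. The scale $2^k/\mathrm{poly}(k)$ had been reached for *monotone* linear formulas [HSZ] and for *random* formulas [CLWYY, HLY].

On the hardness side, unless NP = RP there is no FPRAS for colourings of linear hypergraphs when $k\ge4$ and $\Delta\ge Ckq^{k-1}\ln q$ [GGW]. The same holds for linear $k$-CNF formulas when $\Delta\ge5\cdot2^{k-1}+1$ [QW].

### 1.2 New results

An *instance* consists of:

- a set $V$ of $n$ variables with values in $[q]$, where $q\ge2$;
- a $k$-uniform hypergraph $(V,E)$ with $m$ edges and maximum degree at most $\Delta$, where $k\ge3$;
- a set $B_e\subseteq[q]^e$ of forbidden assignments for each edge $e$.

An assignment $x$ *violates* $e$ if $x_e\in B_e$. It is a *solution* if it violates no edge. Let $\Omega$ be the set of solutions, $\mu$ the uniform measure on $\Omega$, and $P$ the uniform measure on $[q]^V$.

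A class of instances with fixed $k,q,\Delta$ is *tractable* if it has both of the following:

- an algorithm that samples from $\mu$ within total variation distance $\zeta$, in time polynomial in $n/\zeta$;
- a fully polynomial randomized approximation scheme (FPRAS) for $|\Omega|$.

**Theorem 1.** Fix $k,q,\Delta$, and let $\rho$ satisfy $2^{k+1}k\Delta\rho\le1$. The class of instances in which
$$P(x_e\in B_e)\le\rho\qquad\text{and}\qquad P(x_e\in B_e\mid x_{e\cap f}=\sigma)\le\rho$$
for every edge $e$, every edge $f\ne e$ and every $\sigma$, is tractable.

The factor $2^k$ makes Theorem 1 useless for Boolean variables. The second theorem overcomes this for large $k$.

**Theorem 2.** For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that the following holds. Fix $k\ge1/\delta$, $q$ and $\Delta$. The class of instances satisfying (a)–(c) is tractable.

- (a) Any two edges share at most $\delta k$ variables.
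- (b) For each edge $e$, distinct elements of $B_e$ differ in at least three coordinates.
- (c) For each edge $e$, we have $\Delta\cdot P(x_e\in B_e)\le q^{-\varepsilon k}$.

**Corollary 3.** The following are tractable.

1. Proper $q$-colourings of linear $k$-uniform hypergraphs, for all $k\ge3$ and $q\ge2(4k\Delta)^{1/(k-1)}$. In particular, $q\ge7\Delta^{1/(k-1)}$ suffices.
2. The same colourings for all $q\ge2$, when $k\ge k_0(\varepsilon)$ and $\Delta\le q^{(1-\varepsilon)k}$.
3. Solutions of $k$-CNF formulas with $k\ge k_0(\varepsilon)$ and $\Delta\le2^{(1-\varepsilon)k}$, in which any two clauses share at most $\delta(\varepsilon)k$ variables. This includes linear formulas.

**Proposition 4.** Let $k\ge3$, let $q\ge4$ be even, and suppose $q<\Delta^{1/(k-1)}$. Unless NP = RP, proper $q$-colourings of linear $k$-uniform hypergraphs of maximum degree $\Delta$ have neither an FPRAS nor a polynomial-time approximate sampler.

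Part 1 of the corollary and Proposition 4 settle the conjecture of [FGW], with the exact exponent $1/(k-1)$ for every $k\ge3$. The exponents in parts 2 and 3 are optimal by [GGW, QW].

Two limitations should be noted. First, the degree of our polynomial running time depends on $k,q,\Delta$, so the algorithms of [FGW, LWYZZ] are faster where they apply. Second, [GGW] suggest that the critical degree is $q^{k-1}$ up to a factor $\mathrm{poly}(k)$. Our algorithms come within a factor $\min\{k2^{k+1},q^{o(k)}\}$ of $q^{k-1}$, so that finer statement remains open.

### 1.3 Method and credit

Two of our estimates resemble the method of Galvin, McKinley, Perkins, Sarantis and Tetali [GMPST] for the zeros of hypergraph independence polynomials. They control a partition function by adding edges one at a time and bounding each ratio inductively. On a linear hypertree, fixing one edge removes only one vertex from each edge that follows it. A step at activity $\lambda$ therefore costs about $\Delta\lambda^{k-1}$, which gives the scale $\Delta^{-1/(k-1)}$.

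Cycles destroy this argument, and its zero-freeness conclusion is false for general linear hypergraphs [Z]. We show that for sampling it suffices to make a similar estimate on *induced paths*. A standard edge-addition induction accounts for all other edges at a constant cost per path edge.

The reduction to paths uses two independent solutions. One can be transformed into the other by exchanging their values on one cluster at a time, and a large cluster contains many well-separated induced paths. For Theorem 2 the clusters can be too large. We then repeatedly *halve* the set of exchanged variables, in a way that preserves the uniform measure exactly. To my knowledge this halving process is new.

Several ingredients are borrowed.

- Exchanging components of two samples goes back to Jerrum and Sinclair [JS] and van den Berg [vdB]. It was recently used for variance inequalities in [GŠ, HLY].
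- Our witnesses are a variant of the 2-block-trees of [FGW].
- Sampling by adding constraints one at a time is due to Wang and Yin [WY]. Our use of Dirichlet-form decay follows [JMP].

**Notation.** Put $D=k\Delta$. Distances and connectivity among edges refer to the line graph, in which two edges are adjacent if they intersect. A ball of radius $r$ in the line graph contains at most $D^r$ edges.

We use the following standard bound [BCKL]: in a graph of maximum degree at most $\Lambda\ge1$, a given vertex lies in at most $(3\Lambda)^{s-1}$ connected vertex sets of size $s$.

## 2. Adding edges

For $F\subseteq E$, let $Z(F)$ be the $P$-probability that no edge of $F$ is violated. Let $\mu_F$ be $P$ conditioned on that event. The next lemma is an edge-addition induction for nonnegative weights. In this form it is the familiar local lemma estimate of [HSS].

**Lemma 5.** Suppose each edge is violated with $P$-probability at most $p$, where $pD\le1/16$. Then for every $F\subseteq E$ we have $Z(F)>0$, and:

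1. $\mu_F(x_A=\sigma)\le(8/7)^{|A|/k}q^{-|A|}$ for all $A\subseteq V$ and $\sigma\in[q]^A$;
2. $Z(F\cup\{e\})\ge(1-2p)Z(F)$ for all $e\in E$.

*Proof.* We prove the statements together by induction on $|F|$. Positivity follows from $Z(\emptyset)=1$ and statement 2 for proper subsets of $F$.

Let $F_0$ consist of the edges of $F$ that are disjoint from $A$. There are at most $\Delta|A|$ other edges in $F$. Adding them one at a time gives
$$Z(F)\ge(1-2p)^{\Delta|A|}Z(F_0)\ge(7/8)^{|A|/k}Z(F_0),$$
since $(1-2p)^D\ge1-2pD\ge7/8$. By independence, $\mu_F(x_A=\sigma)\le q^{-|A|}Z(F_0)/Z(F)$. This proves statement 1.

Taking $A=e$ gives $\mu_F(x_e\in B_e)\le8p/7\le2p$, which proves statement 2. ∎

Since $(8/7)^2<4/3$, every event $\mathcal A$ that depends on a pair of assignments through at most $kt$ variables satisfies
$$(\mu\otimes\mu)(\mathcal A)\le(4/3)^t\,(P\otimes P)(\mathcal A).\tag{1}$$

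## 3. Exchanging two solutions

This section applies to any instance with $\Omega\ne\emptyset$.

Regard subsets of $V$ as vectors over $\mathbb F_2$, so that $+$ denotes symmetric difference. For a pair of assignments $\omega=(x,y)$ and a set $S\subseteq V$, let $\omega^S$ be the pair obtained by exchanging $x_v$ and $y_v$ for all $v\in S$. Then $(\omega^S)^{S'}=\omega^{S+S'}$. Call $\omega$ *valid* if both $x$ and $y$ are solutions.

### 3.1 The halving process

Draw $\omega\sim\mu\otimes\mu$ and put $W_0=V$. Given $W_0\supseteq\dots\supseteq W_j$, let $H_j$ be their linear span, and set
$$\mathcal S_j(\omega)=\{S\subseteq W_j:\ \omega^{S+h}\text{ is valid for every }h\in H_j\}.$$
Choose $W_{j+1}$ uniformly from $\mathcal S_j(\omega)$. This process is used only in the analysis.

Call $\omega$ *admissible* for the chain $W_0,\dots,W_j$ if $\omega^h$ is valid for every $h\in H_j$. The process maintains admissibility. It holds for $j=0$ because $\omega^V=(y,x)$, and it passes from $j$ to $j+1$ because $H_{j+1}=H_j\cup(W_{j+1}+H_j)$. In particular $\emptyset\in\mathcal S_j(\omega)$, so the process is well defined.

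For $I\subseteq\{0,\dots,j\}$, write $h_I=\sum_{i\in I}W_i$.

**Lemma 6.**

1. Fix a chain $V=W_0\supseteq\dots\supseteq W_j$. Let $g=h+S$ with $h\in H_j$ and $S\subseteq W_j$. If $\omega$ and $\omega^g$ are both admissible, then the outcomes $(\omega,W_1,\dots,W_j)$ and $(\omega^g,W_1,\dots,W_j)$ are equally likely.
2. For each fixed $I\subseteq\{0,\dots,j\}$, replacing $\omega$ by $\omega^{h_I}$ preserves the law of $(\omega,W_1,\dots,W_j)$. In particular $\omega^{h_I}\sim\mu\otimes\mu$.
3. Replacing $W_{j+1}$ by $W_j+W_{j+1}$ preserves the law of $(\omega,W_1,\dots,W_{j+1})$.

*Proof.* An outcome has probability zero unless $\omega$ is admissible. If it is admissible, its probability is
$$|\Omega|^{-2}\prod_{i<j}|\mathcal S_i(\omega)|^{-1}.$$
Fix $i<j$. Since the chain is nested, we can write $g=h'+S'$ with $h'\in H_i$ and $S'\subseteq W_i$. Then $\mathcal S_i(\omega^g)=\mathcal S_i(\omega)+S'$, so the two families have equal size. This proves statement 1.

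For a fixed chain, $\omega\mapsto\omega^{h_I}$ is an involution on admissible pairs. So statement 2 follows from statement 1.

Finally, $W_j\in H_j$ implies $\mathcal S_j(\omega)+W_j=\mathcal S_j(\omega)$, which proves statement 3. ∎

### 3.2 A variance inequality

Stop the process at a level $J\ge0$. Call an edge $e$ *alive* if the first assignment of $\omega^{h+S}$ violates $e$ for some $h\in H_J$ and some $S\subseteq W_J$. Let $\alpha(L)$ be the probability that some connected set of alive edges has more than $L$ edges.

An *$L$-patch* is either a single variable or the union of a connected set of at most $L$ edges. Write $x\sim x'$ if $x$ and $x'$ are distinct solutions that agree outside some $L$-patch. Define
$$\mathcal E_L(\varphi)=\sum_{x\in\Omega}\mu(x)\sum_{x'\sim x}\big(\varphi(x)-\varphi(x')\big)^2.$$

**Lemma 7.** Every function $\varphi:\Omega\to[0,1]$ satisfies
$$\operatorname{Var}_\mu\varphi\le4^J\big(n^2\mathcal E_L(\varphi)+\alpha(L)\big).$$

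*Proof.* For a valid pair $\omega=(x,y)$, write $\varphi(\omega)=\varphi(x)$. Put
$$a_j=\mathbb E\big(\varphi(\omega)-\varphi(\omega^{W_j})\big)^2.$$
Then $a_0=2\operatorname{Var}_\mu\varphi$. By Lemma 6(2) and then Lemma 6(3),
$$\mathbb E\big(\varphi(\omega^{W_j})-\varphi(\omega^{W_{j+1}})\big)^2=\mathbb E\big(\varphi(\omega)-\varphi(\omega^{W_j+W_{j+1}})\big)^2=a_{j+1}.$$
The triangle inequality in $L^2$, through the intermediate point $\omega^{W_{j+1}}$, now gives $a_j\le4a_{j+1}$. It remains to show that $a_J\le n^2\mathcal E_L(\varphi)+\alpha(L)$.

Let $\mathcal G$ be the event that every component of alive edges has at most $L$ edges. Its complement contributes at most $\alpha(L)$ to $a_J$.

On $\mathcal G$, partition $V$ into $L$-patches: the unions of the alive components, and the remaining single variables. Order the parts by their least elements, and pad with empty sets to obtain $K_1,\dots,K_n$. Replacing $\omega$ by $\omega^S$ with $S\subseteq W_J$ does not change the set of alive edges. It therefore changes neither $\mathcal G$ nor this ordered partition.

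Let $U$ be the intersection of $W_J$ with any union of parts. We claim that $\omega^U$ is admissible. Fix $h\in H_J$ and consider the first assignment of $\omega^{U+h}$.

- It satisfies every edge that is not alive, by definition.
- An alive edge lies within one part. On that edge, $\omega^{U+h}$ agrees with $\omega^h$ or with $\omega^{W_J+h}$, and both are valid.

The second assignment of $\omega^{U+h}$ is the first assignment of $\omega^{U+h+V}$, and $h+V\in H_J$. This proves the claim.

Put $U_i=W_J\cap(K_1\cup\dots\cup K_i)$, so that $U_0=\emptyset$ and $U_n=W_J$. By the above and Lemma 6(1), the map $\omega\mapsto\omega^{U_{i-1}}$ is a probability-preserving involution of $\mathcal G$. Hence
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\big(\varphi(\omega^{U_{i-1}})-\varphi(\omega^{U_i})\big)^2\Big]=\mathbb E\Big[\mathbf 1_{\mathcal G}\big(\varphi(\omega)-\varphi(\omega^{W_J\cap K_i})\big)^2\Big]\le\mathcal E_L(\varphi).$$
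The last inequality holds because $x$ has law $\mu$, and the first assignment of $\omega^{W_J\cap K_i}$ is a solution that agrees with $x$ outside $K_i$.

Telescoping over $i$ and applying Cauchy–Schwarz, we find that $\mathcal G$ contributes at most $n^2\mathcal E_L(\varphi)$ to $a_J$. ∎

## 4. From induced paths to an algorithm

Fix an integer $\theta\ge1$. A *$\theta$-path* is a sequence of $\theta$ distinct edges in which two edges intersect exactly when they are consecutive.

An *$s$-witness* is a set of $s$ $\theta$-paths with two properties:

- the paths are at pairwise distance at least 4;
- joining the paths at distance exactly 4 gives a connected graph.

List the $\theta s$ edges of a witness path by path. We will use the following hypertree property:

> **(T)** Each edge meets the union of the earlier edges only within its predecessor on its path. Each variable lies in at most two edges of the witness.

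**Lemma 8.**

1. There are at most $m(3\theta^2D^{\theta+3})^s$ $s$-witnesses.
2. Every connected set $\mathcal C$ of more than $s\theta D^{\theta+3}$ edges contains all the edges of some $s$-witness.

*Proof.* There are at most $mD^{\theta-1}$ $\theta$-paths, and each edge lies on at most $\theta D^{\theta-1}$ of them. At most $\theta D^4$ edges lie within distance 4 of a given path. So each path is within distance 4 of at most $\theta^2D^{\theta+3}$ paths. Statement 1 follows from the bound on connected sets.

For statement 2, we choose the paths one at a time. A shortest path in the line graph restricted to $\mathcal C$ is an induced path of the line graph. Since $|\mathcal C|>D^\theta$, some such shortest path has at least $\theta$ edges. Its first $\theta$ edges form the first path.

Now suppose $1\le i<s$ paths have been chosen, with edge set $T$. At most $i\theta D^{\theta+3}$ edges lie within distance $\theta+3$ of $T$. So some $f\in\mathcal C$ has distance at least $\theta+4$ from $T$.

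Take a shortest path within $\mathcal C$ from the set $\{e\in\mathcal C:\operatorname{dist}(e,T)\le4\}$ to $f$. Its first edge is at distance exactly 4 from $T$, and all its other edges are farther away. It has more than $\theta$ edges. Take its first $\theta$ edges as the next path. ∎

**Proposition 9.** Consider a class of instances with fixed $k,q,\Delta$ that is closed under deleting edges and satisfies the hypothesis of Lemma 5. Suppose there are constants $J,\theta,w$ with
$$\gamma:=3\theta^2D^3(Dw)^\theta<1$$
such that, in every instance and for every $s\ge1$, every $s$-witness $T$ satisfies
$$\Pr(\text{all edges of }T\text{ are alive})\le w^{\theta s}.$$
Then the class is tractable.

*Proof.* Put $L=s\theta D^{\theta+3}$. Lemma 8 and a union bound give $\alpha(L)\le m\gamma^s$.

**The Markov chain.** Given $\eta\in(0,1)$, choose $s=O(\log(n/\eta))$ such that $4^Jm\gamma^s\le\eta^2/2$. List all pairs $(K,\sigma)$ where $K$ is an $L$-patch and $\sigma\in[q]^K$. Their number $N$ satisfies
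$$N\le nq+mL(3D)^Lq^{kL}=(n/\eta)^{O(1)}.$$
The list can be built in polynomial time by growing connected sets one edge at a time.

Define a chain $Q$ on $\Omega$ as follows. With probability $1/2$, do nothing. Otherwise choose $(K,\sigma)$ uniformly from the list, and overwrite $x_K$ by $\sigma$ if the result is a solution.

The chain is symmetric and lazy, so its eigenvalues lie in $[0,1]$. We do not need it to be irreducible. Since $Q(x,x')\ge1/(2N)$ whenever $x\sim x'$,
$$\mathcal E_L(\varphi)\le4N\langle\varphi,(\mathrm{Id}-Q)\varphi\rangle_\mu.$$
Let $\varphi$ take values in $[0,1]$. Then so does $Q^\tau\varphi$, and the spectral theorem gives
$$\langle Q^\tau\varphi,(\mathrm{Id}-Q)Q^\tau\varphi\rangle_\mu\le\max_{0\le z\le1}(1-z)z^{2\tau}\le\frac1{2\tau}.$$
Take $\tau=\lceil4^{J+1}n^2N/\eta^2\rceil$. Lemma 7 then gives
$$\operatorname{Var}_\mu(Q^\tau\varphi)\le\eta^2.\tag{2}$$

Let $X_1$ have law $\mu$, and obtain $X_{j+1}$ from $X_j$ by $\tau$ steps of $Q$. For any $A\subseteq\Omega$ and any event $\mathcal A$ determined by $X_1,\dots,X_j$, inequality (2) implies
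$$\big|\Pr(\mathcal A,\ X_{j+1}\in A)-\Pr(\mathcal A)\mu(A)\big|\le\mathbb E\big|Q^\tau\mathbf 1_A(X_j)-\mu(A)\big|\le\eta.$$
By induction, for all $A_1,\dots,A_j\subseteq\Omega$,
$$\Big|\Pr(X_1\in A_1,\dots,X_j\in A_j)-\prod_{i\le j}\mu(A_i)\Big|\le j\eta.\tag{3}$$

**Sampling.** Order the edges. Let $\Omega_i$ be the solution set of the first $i$ edges, and let $\mu_i$ be uniform on $\Omega_i$. Then $\mu_0=P$. By Lemma 5, $z_i:=\mu_{i-1}(\Omega_i)\ge1/2$.

Given $X_1$ with law $\mu_{i-1}$, generate $X_2,\dots,X_\ell$ as above, using the chain for the first $i-1$ edges. Return the first $X_j$ that lies in $\Omega_i$, and report failure if there is none.

By (3), the probability of returning an element of a set $A\subseteq\Omega_i$ is within $\ell^2\eta$ of
$$\sum_{j=1}^{\ell}(1-z_i)^{j-1}\mu_{i-1}(A)=\mu_i(A)\big(1-(1-z_i)^\ell\big).$$
So the output is within total variation distance $\ell^2\eta+2^{-\ell}$ of $\mu_i$.

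Start from a uniform assignment and perform this step for $i=1,\dots,m$. Randomized maps do not increase total variation distance, so the errors add. With $\ell=\lceil\log_2(2m/\zeta)\rceil$ and $\eta=\zeta/(2m\ell^2)$, the total error, including failure, is at most $\zeta$. The running time is polynomial in $n/\zeta$.

**Counting.** We have $|\Omega|=q^n\prod_i z_i$ with every $z_i\ge1/2$. By Hoeffding's inequality, polynomially many independent runs of the sampler estimate all the $z_i$ to additive error $\zeta/(8m)$, with probability at least $3/4$. The product of the estimates then has relative error at most $\zeta$. ∎

## 5. Proof of Theorem 1

The class is closed under deleting edges. Lemma 5 applies because $\rho D\le2^{-k-1}\le1/16$.

Take $J=0$. An edge $e$ is then alive exactly when it is violated by one of the $2^k$ ways of choosing $x_v$ or $y_v$ at each $v\in e$.

Let $T$ be a witness with $t=\theta s$ edges. Under $P\otimes P$, reveal $\omega$ on these edges in order. By (T), when we reach an edge $e$, its revealed variables are either none or those of $e\cap f$, where $f$ is its predecessor.

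Each of the $2^k$ mixed assignments is uniform on the unrevealed variables. It therefore violates $e$ with conditional probability at most $\rho$. By (1),
$$\Pr(\text{all edges of }T\text{ are alive})\le\Big(\frac43\cdot2^k\rho\Big)^t\le\Big(\frac2{3D}\Big)^t.$$
Put $w=2/(3D)$, and choose $\theta$ so large that $3\theta^2D^3(2/3)^\theta<1$. Proposition 9 completes the proof. ∎

## 6. Proof of Theorem 2

If each step of the halving process kept each variable independently with probability $1/2$, an edge would typically have about $2^{J+1+2^{-J}k}$ mixed assignments instead of $2^k$. We show that, on a witness, the true process is dominated by this independent one up to an affordable factor.

### 6.1 Constants

Put $\xi=\varepsilon/5$ and $\theta=\lceil4/\xi\rceil$. Choose an integer $J\ge1$ with $1+3\cdot2^{-J}\le2^\xi$. Set
$$r=2J/\xi,\qquad R=2^Jr,\qquad u=\lceil2R\theta/\varepsilon\rceil.$$
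These constants depend only on $\varepsilon$. We can therefore choose $\delta>0$ so small that, for all $k\ge1/\delta$ and $q\ge2$,
$$2\theta k^2q^{1+u\delta k}\le q^{\varepsilon k/2},\qquad 2(Ru+1)\le k,\tag{4}$$
$$2^{J+3}q^{\delta k}\le q^{\xi k},\qquad16k\le q^{\xi k},\qquad3\theta^2<q^k.\tag{5}$$

Let $p=q^{-\varepsilon k}/\Delta$, which bounds all violation probabilities. We may assume $p\ge q^{-k}$, since otherwise no assignment is forbidden. Then (5) gives $pD\le1/16$ and $D\le kq^{(1-\varepsilon)k}\le q^k$. So Lemma 5 applies. The class is also closed under deleting edges.

Fix an $s$-witness $T$, with $t=\theta s$ edges. Let $A_1,\dots,A_s$ be the variable sets of its paths, and let $A$ be their union. Thus $|A|\le kt$.

We will use twice the following fact: under $P$, conditioning on the values of $j$ variables multiplies the probability of an event by at most $q^j$.

### 6.2 Few variables are blocked

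For a valid pair $\omega$, let $\beta(\omega)$ be the number of $v\in A$ for which $\omega^{\{v\}}$ is not valid.

**Lemma 10.** $\mathbb E_{\mu\otimes\mu}\,q^{R\beta}\le q^{kt}$.

*Proof.* For a solution $x$, let $c_i(x)$ count the variables $v\in A_i$ such that changing $x_v$ alone can violate an edge. Put $c=\sum_ic_i$. Then $\beta(x,y)\le c(x)+c(y)$.

Call an edge $e$ *critical* for $x$ if $x_e$ is at Hamming distance one from an element of $B_e$. This has $P$-probability at most $kqp$.

Each variable counted by $c_i$ gives a critical edge meeting $A_i$. Distinct variables give distinct edges, since otherwise two elements of some $B_e$ would be at distance two, contrary to (b).

Let $N_i(x)$ be the number of $u$-element sets of critical edges that all meet $A_i$. If $c_i\ge u$, then $N_i\ge1$. Since $c_i\le\theta k$ always holds,
$$q^{Rc_i}\le q^{Ru}+q^{R\theta k}N_i.\tag{6}$$

Fix $I\subseteq\{1,\dots,s\}$. For each $i\in I$, choose $u$ distinct edges meeting $A_i$. There are at most $(\theta k\Delta)^{u|I|}$ ways to do this.

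Edges chosen for different $i$ are disjoint, because the paths are at distance at least 4. By (a), each chosen edge therefore shares at most $u\delta k$ variables with all the other chosen edges together. Revealing the edges in turn, the $P$-probability that all are critical is at most $(kq^{1+u\delta k}p)^{u|I|}$.

By Lemma 5(1), passing from $P$ to $\mu$ costs less than a factor 2 per edge. Using (4) and the choice of $u$, we get
$$\mathbb E_\mu\prod_{i\in I}N_i\le\big(2\theta k^2q^{1+u\delta k}p\Delta\big)^{u|I|}\le q^{-\varepsilon ku|I|/2}\le q^{-R\theta k|I|}.$$
Multiplying (6) over $i$ and expanding the product gives
$$\mathbb E_\mu q^{Rc}\le(q^{Ru}+1)^s\le q^{(Ru+1)s}.$$
Since $x$ and $y$ are independent, $\mathbb E\,q^{R\beta}\le q^{2(Ru+1)s}$. By (4), this is at most $q^{kt}$. ∎

### 6.3 Comparison with independent halving

**Lemma 11.** Let $S$ be uniform in a nonempty family $\mathcal S$ of subsets of a finite set $W$. Let $A'\subseteq W$, and put
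$$d(S)=|\{v\in A':S+\{v\}\notin\mathcal S\}|.$$
Then for every $\sigma\subseteq A'$,
$$\Pr(S\cap A'=\sigma)\le2^{-|A'|}\,\mathbb E\,2^{d(S)}.$$

*Proof.* This follows from the edge-isoperimetric inequality for the cube, whose entropy proof we include. Condition on $S\setminus A'$. Then $S\cap A'$ is uniform in some family $\mathcal T$.

Given all the other coordinates, the coordinate $v\in A'$ is a fair bit if $S+\{v\}\in\mathcal S$, and is determined otherwise. The entropy of a vector is at least the sum of the entropies of its coordinates, each conditioned on all the others. Hence
$$\log_2|\mathcal T|\ge|A'|-\mathbb E[d(S)\mid S\setminus A'].$$
The conditional probability that $S\cap A'=\sigma$ is at most $1/|\mathcal T|$. Apply Jensen's inequality and average over $S\setminus A'$. ∎

For $0\le j<J$, define
$$\Gamma_j=\mathbb E\Big[\prod_{I\subseteq\{0,\dots,j\}}2^{\beta(\omega^{W_{j+1}+h_I})}\ \Big|\ \omega,W_1,\dots,W_j\Big].$$

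Suppose $S\in\mathcal S_j(\omega)$ and $v\in A\cap W_j$, but $S+\{v\}\notin\mathcal S_j(\omega)$. Then $v$ is counted by $\beta(\omega^{S+h_I})$ for some $I\subseteq\{0,\dots,j\}$. So Lemma 11, applied with $A'=A\cap W_j$, gives
$$\Pr(W_{j+1}\cap A=\sigma\mid\omega,W_1,\dots,W_j)\le2^{-|A\cap W_j|}\,\Gamma_j.\tag{7}$$

By Lemma 6(2), each of the $2^{j+1}$ pairs $\omega^{W_{j+1}+h_I}$ has law $\mu\otimes\mu$. Jensen's inequality, Hölder's inequality and Lemma 10 give
$$\mathbb E\,\Gamma_j^r\le\mathbb E_{\mu\otimes\mu}\,2^{r2^{j+1}\beta}\le\mathbb E_{\mu\otimes\mu}\,q^{R\beta}\le q^{kt}.$$

Let $\mathcal R$ be the event that $\Gamma_j\le q^{\xi kt/J}$ for all $j<J$. Since $r\xi/J=2$, Markov's inequality gives
$$\Pr(\mathcal R^c)\le Jq^{-kt}\le Jp^t.\tag{8}$$

Each $\Gamma_j$ is determined before $W_{j+1}$ is chosen. Applying (7) successively, for every chain $A=\sigma_0\supseteq\dots\supseteq\sigma_J$ we obtain
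$$\Pr\big(\mathcal R,\ W_j\cap A=\sigma_j\text{ for all }j\ \big|\ \omega\big)\le q^{\xi kt}\prod_{j<J}2^{-|\sigma_j|}.\tag{9}$$

The product in (9) is the probability of the chain under independent halving, in which $\sigma_{j+1}$ is a uniform subset of $\sigma_j$. Write $\mathbb E_\sigma$ for expectation under that law. Each variable of $A$ then lies in $\sigma_J$ independently with probability $2^{-J}$. Therefore
$$\mathbb E_\sigma4^{|\sigma_J|}=(1+3\cdot2^{-J})^{|A|}\le q^{\xi kt}.\tag{10}$$

### 6.4 Completing the proof

Whether all edges of $T$ are alive depends only on the restriction of $\omega$ to $A$ and on the sets $\sigma_j=W_j\cap A$. Fix such a chain $\sigma$, and draw $\omega$ from $P\otimes P$.

An edge $e\in T$ is alive only if it is violated by one of at most $2^{J+1+|e\cap\sigma_J|}$ prescribed mixtures of $x$ and $y$. Reveal the edges in order. By (T) and (a), each mixture violates $e$ with conditional probability at most $q^{\delta k}p$. By (T) we also have $\sum_{e\in T}|e\cap\sigma_J|\le2|\sigma_J|$. So all edges of $T$ are alive with $(P\otimes P)$-probability at most
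$$\big(2^{J+1}q^{\delta k}p\big)^t\,4^{|\sigma_J|}.$$

Combining this with (1), (8), (9) and (10), we find for the true process that
$$\Pr(\text{all edges of }T\text{ are alive})\le Jp^t+\big(2^{J+2}q^{(2\xi+\delta)k}p\big)^t\le\big(2^{J+3}q^{(2\xi+\delta)k}p\big)^t.$$
By (5), this is at most $w^t$, where $w=q^{3\xi k}p$.

Finally, $Dw=kq^{-2\xi k}\le q^{-\xi k}$. Since $D\le q^k$ and $\xi\theta\ge4$,
$$3\theta^2D^3(Dw)^\theta\le3\theta^2q^{3k}q^{-4k}<1.$$
Proposition 9 completes the proof. ∎

## 7. Applications and hardness

*Proof of Corollary 3.* For colourings, $B_e$ consists of the $q$ constant assignments. An edge is monochromatic with probability $q^{1-k}$, even given the colour of one of its vertices. In a linear hypergraph we may therefore take $\rho=q^{1-k}$.

The hypothesis of Theorem 1 becomes $q^{k-1}\ge2^{k+1}k\Delta$, that is, $q\ge2(4k\Delta)^{1/(k-1)}$. For $k\ge3$ we have $2(4k)^{1/(k-1)}\le2\sqrt{12}<7$. This proves part 1.

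Distinct constant assignments differ in all $k\ge3$ coordinates. If $\Delta\le q^{(1-\varepsilon)k}$ and $k\ge2/\varepsilon$, then $\Delta q^{1-k}\le q^{-\varepsilon k/2}$. Theorem 2, applied with $\varepsilon/2$, gives part 2.

A clause forbids a single assignment, of probability $2^{-k}$. Theorem 2 with $q=2$ gives part 3. ∎

*Proof of Proposition 4.* The Potts partition function of a graph $G$ is
$$Z_G(B)=\sum_{x\in[q]^{V(G)}}B^{\#\{\text{edges monochromatic under }x\}}.$$
Galanis, Štefankovič and Vigoda [GŠV, Theorem 1.2] prove the following. For even $q\ge4$, $\Delta\ge3$ and $0\le B<1-q/\Delta$, there is no FPRAS for $Z_G(B)$ on $\Delta$-regular graphs unless NP = RP.

Add $k-2$ new private vertices to each edge of a $\Delta$-regular graph $G$. The result is a linear $k$-uniform hypergraph of maximum degree $\Delta$. Its number of proper $q$-colourings is
$$q^{(k-2)|E(G)|}\,Z_G(1-q^{2-k}).$$
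The inequality $1-q^{2-k}<1-q/\Delta$ is equivalent to $\Delta>q^{k-1}$. This rules out an FPRAS.

In these hypergraphs every edge has a private vertex. So when the edges are added one at a time, each ratio $z_i$ is at least $1-1/q\ge1/2$. A sampler would therefore give an FPRAS, as in the proof of Proposition 9. ∎
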